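\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\numberwithin{equation}{section}

\begin{document}
\title{Constellations in sparse sets without pseudo-randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

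\begin{abstract}
Let $H$ be the set of points of $[N]^d$ at which finitely many given linear forms take values in arbitrary prescribed sets of integers. We prove that every relatively dense subset of $H$ contains a homothetic copy of any given finite set, provided only that $H$ has density at least $\exp(-(\log\log N)^c)$. For Cartesian products, and shapes that take at most two values in every coordinate but one, the density may be as small as $\exp(-(\log N)^c)$. This second range is best possible apart from the value of $c$.
\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Background.}
Furstenberg and Katznelson \cite{FK1} showed that a dense subset of $\Z^d$ contains a homothetic copy of every finite set. Their theorem has been transferred to several sparse sets. Tao \cite{T} treated the Gaussian primes; see also Conlon, Fox and Zhao \cite{CFZ}. Cartesian powers of the primes were treated by Cook, Magyar and Titichetrakun \cite{CMT}, by Tao and Ziegler \cite{TZ}, and by Fox and Zhao \cite{FZ}. All of these proofs require a pseudo-random weight attached to the sparse set, and obtain it from number theory.

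In one dimension such a weight is no longer needed, since the quasipolynomial bounds for Szemer\'edi's theorem in \cite{O} apply to every set as dense as the primes. In higher dimensions, bounds of this strength are known for corners \cite{JLLOS}. For a general shape, however, the hypergraph regularity method \cite{G} gives bounds of Ackermann type. This leaves the following question. Suppose that a sparse set is built from one-dimensional sets, for instance as their product. Does its size alone guarantee a relative multidimensional Szemer\'edi theorem?

A large product $S_1\times\dots\times S_d$ does contain cubic grids, as one sees by applying Szemer\'edi's theorem along a diagonal. But most points of the grids so obtained might lie in a negligible part of the product, which a relatively dense subset can avoid. We give two ways of producing grids that are evenly distributed. The first constructs a pseudo-random weight from the given sets, after passing to a suitable cube. The second finds progressions of whole random samples, rather than of single points, and so adds one factor at a time.

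\subsection{Main Results.}
Write $[N]=\{1,\dots,N\}$. For a finite set $F\subseteq\Z^d$, a \emph{constellation of shape} $F$ is a set $x+rF$ with $x\in\Z^d$ and $r\in\N=\{1,2,\dots\}$.

\begin{defin}
Let $\LL=(\ell_1,\dots,\ell_J)$ be integer linear forms on $\Z^d$. An $\LL$-set in $[N]^d$ is a set
\[H=\{x\in[N]^d:\ \ell_j(x)\in S_j\ \text{ for }1\le j\le J\},\]
where $S_1,\dots,S_J\subseteq\Z$ are arbitrary.
\end{defin}

Cartesian products are examples, and so is the set of $(x,y)$ for which $x$, $y$, $x+y$ and $x-y$ all lie in a given set.

\begin{thm}\label{main}
Given $\LL$, a finite $F\subseteq\Z^d$ and $0<\de\le1$, there is $c>0$ such that the following holds for large $N$. If $H$ is an $\LL$-set in $[N]^d$ with
\[|H|\ge N^d\exp(-(\log\log N)^c),\]
then every $A\subseteq H$ with $|A|\ge\de|H|$ contains a constellation of shape $F$.
\end{thm}

For products, much sparser factors are allowed in two cases.

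\begin{thm}\label{product}
Given a finite $F\subseteq\Z^d$ and $0<\de\le1$, there is $c>0$ such that the following holds for large $N$. Let $S_1,\dots,S_d\subseteq[N]$ satisfy $|S_i|\ge N\exp(-(\log N)^c)$, and suppose that either

(i) each of the last $d-1$ coordinates takes at most two values on $F$, or

(ii) $d=2$ and $|S_1|\ge N\exp(-(\log\log N)^c)$.

\noindent Then every $A\subseteq S_1\times\dots\times S_d$ with $|A|\ge\de|S_1|\cdots|S_d|$ contains a constellation of shape $F$.
\end{thm}

\begin{cor}\label{reciprocal}
Let $S\subseteq\N$ satisfy $\sum_{s\in S}1/s=\infty$, and let $A\subseteq S^d$ satisfy
\[\liminf_{N\to\infty}\frac{|A\cap[N]^d|}{|S\cap[N]|^d}>0.\]
Then, for every $k$, the set $A$ contains infinitely many constellations of shape $[k]\times\{0,1\}^{d-1}$.
\end{cor}

\noindent\textbf{Remarks:} For $d=1$, Theorem \ref{main} has the form of the bound of Leng, Sah and Sawhney \cite{LSS2}, and Corollary \ref{reciprocal} is Erd\H{o}s's conjecture, proved in \cite{O}. Theorem \ref{product} and its corollary use the main theorem of the preprint \cite{O}; Theorem \ref{main} does not.

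Taking for $S_1$ the progression-free set of Behrend \cite{B} shows that Theorem \ref{product}(i) fails for $F=[3]\times\{0,1\}^{d-1}$ at density $\exp(-C\sqrt{\log N})$.

We do not prove Corollary \ref{reciprocal} for all shapes. For general shapes and arbitrary factors as sparse as the primes, the question above is therefore left open. The one-dimensional statement that our method lacks is identified at the end of Section 3.

\subsection{Density Theorems and Nilsequences.}
Throughout, $C$ denotes a large constant that may change from line to line. It and all implied constants may depend on the fixed data, such as $\LL,F,\de$, but never on the sets or on their densities. Averages are denoted by $\EE$.

\begin{thmA}[Furstenberg--Katznelson \cite{FK1,FK2}] Let $\de>0$.

(i) For every finite $F\subseteq\Z^d$ there is $K$ such that each subset of $[K]^d$ of density at least $\de$ contains a constellation of shape $F$.

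(ii) For every finite alphabet $\Sigma$ there is $n$ such that each subset of $\Sigma^n$ of density at least $\de$ contains a combinatorial line.
\end{thmA}

A combinatorial line consists of the $|\Sigma|$ words that have one common letter on a given nonempty set of positions, and prescribed letters elsewhere.

\begin{thmB}[OpenAI \cite{O}]
For $k\ge3$ there is $A_k$ such that every subset of $[M]$ of density at least $\al$ contains a nonconstant $k$-term progression, whenever $\log M\ge A_k(2+\log(1/\al))^{A_k}$.
\end{thmB}

For a function $f$ supported on an interval $I$, the Gowers norm $\|f\|_{U^{s+1}(I)}$ is the ratio of the $U^{s+1}$ norms of $f$ and $\1_I$ in any sufficiently large cyclic group. By a \emph{nilsequence of degree $s$ and cost $\Delta$} we mean a sequence $\Psi(g(n)\Gamma)$ of the following kind. The nilmanifold $G/\Gamma$ has degree $s$, dimension at most $\Delta$ and complexity at most $e^\Delta$, the sequence $g$ is polynomial, and $\Psi$ is bounded by $1$ and $e^\Delta$-Lipschitz. This class is closed under taking real and imaginary parts and under the substitutions $n\mapsto a+qn$. We need only two further properties, which are \cite[Theorem 1.2]{LSS1} and \cite[Lemma 2.1]{LSS2}.

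\begin{thmC}[Leng--Sah--Sawhney] For $s\ge1$ there is $C$ such that the following hold for $P,\Delta\ge2$.

(i) If $|f|\le1$ and $\|f\|_{U^{s+1}([M])}\ge e^{-P}$, then there is a nilsequence $\chi$ of degree $s$ and cost $P^C$ with $|\EE_{n\in[M]}f(n)\overline{\chi(n)}|\ge\exp(-P^C)$.

(ii) Given $T\ge1$ nilsequences of degree $s$ and cost $\Delta$, put $\gamma=(T\Delta)^{-C}$. Then $[M]$ can be partitioned into at most $2M^{1-\gamma}$ progressions, on each of which every one of the nilsequences varies by at most $\exp(\Delta^C)M^{-\gamma}$.
\end{thmC}

\subsection{Outline of the Paper.}
Section 2 shows that an $\LL$-set either satisfies the relative theorem or is unevenly distributed over a family of large cubes. Making the ambient sets uniform by passing to substructures goes back to Shkredov \cite{Sh}, and appears for higher-order norms in work of Peluse \cite{P}. Our partitions into progressions follow \cite{LSS2}, and the weighted choice of a random grid is that of Fox and Zhao \cite{FZ}.

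Section 3 contains the sampling argument for products, and Section 4 deduces the main results. The Appendix proves a statement on difference sets used in Section 3, by the method of Kelley and Meka \cite{KM}.

\section{Construction of a pseudo-random weight.}

Zero forms can be dropped, conditions on proportional forms can be merged, and a form can be added with $S_j=\Z$. We may therefore assume that the $\ell_j$ are nonzero, pairwise non-proportional, and include the $d$ coordinate functions.

A \emph{cube of side} $M$ is a set $Q=x_0+q[M]^d$ with $q\in\N$. We write $h_Q=|H\cap Q|/|Q|$.

\begin{prop}\label{dichotomy}
Given $\LL,F,\de$, put $\eps=\de/40$. There is $C$ such that the following holds when $p\ge C$ and $\log M\ge\exp(p^C)$. Let $H$ be an $\LL$-set in $[M]^d$ of density $h\ge e^{-p}$. Suppose that some $A\subseteq H$ with $|A|\ge\de|H|$ contains no constellation of shape $F$. Then there are disjoint cubes $Q\subseteq[M]^d$ of side at least $M^{\exp(-p^C)}$, covering all but $e^{-2p}M^d$ points, such that
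\begin{equation}\label{uneven}
\sum_Q|Q|\,|h_Q-h|\ge\eps hM^d.
\end{equation}
\end{prop}

We begin with a counting lemma and a regularity lemma.

\begin{lemma}\label{counting}
Let $\psi_1,\dots,\psi_t$ be nonzero, pairwise non-proportional integer linear forms on $\Z^D$ that include the coordinate functions, and let $s\ge t$. If $|f_i|\le1$ and $f_i$ is supported on an interval $I_i\subseteq[-CM,CM]$, then
\[\Big|\sum_{y\in\Z^D}\prod_{i=1}^tf_i(\psi_i(y))\Big|\ll M^D\min_i\|f_i\|_{U^{s+1}(I_i)}.\]
\end{lemma}

\begin{proof}
Choose a prime $M'\asymp M$ exceeding a large multiple of $M$. The forms remain nonzero and pairwise non-proportional modulo $M'$. Since the coordinates are among them, there is no wrap-around, and the sum may be taken over $(\Z/M'\Z)^D$. By the generalized von Neumann inequality \cite[Theorem 2.3]{GW}, the corresponding average is at most $\|f_i\|_{U^{s+1}(\Z/M'\Z)}$ in absolute value, for every $i$. This norm is at most $\|f_i\|_{U^{s+1}(I_i)}$.
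\end{proof}

\begin{lemma}\label{regularity}
For $s\ge1$ there is $C_1$ with the following property. Let $P\ge2$, $\eta=e^{-P}$ and $\gamma=\exp(-P^{C_1})$, and let $S$ be a subset of an interval $I$. Then there are a partition $\BB$ of $I$ and a set $E\subseteq I$ with $|E|\le\eta|I|$ such that, with $g=\EE(\1_S|\BB)$,

(a) $\|(\1_S-g)b\|_{U^{s+1}(I)}\le\eta$ for every $\BB$-measurable $b:I\to[-1,1]$;

(b) every progression $I'\subseteq I$ with $\log|I'|\ge1/\gamma$ can be partitioned into at most $2|I'|^{1-\gamma}$ progressions, each contained either in $E$ or in one atom of $\BB$.
\end{lemma}

\begin{proof}
Let $\Delta=P^C$ be as in Theorem C(i), and put $\sigma=e^{-\Delta}$ and $\kappa=\eta\sigma^3/128$. Start with the trivial partition and $E=\emptyset$.

If (a) fails for some $b$, there is a real nilsequence $\chi$ of cost $\Delta$ with $|\EE_I(\1_S-g)b\chi|\ge\sigma/2$. Cut the real line into intervals of length $\sigma/4$. By averaging over translates of the cuts, we may arrange that $\chi(n)$ lies within $\kappa$ of a cut for at most $8\kappa|I|/\sigma$ values of $n\in I$. Add these $n$ to $E$, and refine $\BB$ to $\BB'$ according to the interval containing $\chi(n)$.

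Put $g'=\EE(\1_S|\BB')$ and $\chi'=\EE(\chi|\BB')$. Since $|\chi-\chi'|\le\sigma/4$,
\[|\EE_I(g'-g)b\chi'|=|\EE_I(\1_S-g)b\chi'|\ge\sigma/4.\]
Hence $\EE_Ig'^2-\EE_Ig^2=\EE_I(g'-g)^2\ge\sigma^2/16$. The process therefore stops after $T\le16/\sigma^2$ steps. At that point (a) holds and $|E|\le\eta|I|$.

If $T=0$ then (b) is trivial. Otherwise apply Theorem C(ii) to the restrictions of the $T$ nilsequences to $I'$. If $C_1$ is large enough, we obtain at most $2|I'|^{1-\gamma}$ progressions on which every nilsequence varies by less than $\kappa$. Such a progression lies in one atom as soon as it has a point outside $E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
Take $K$ from Theorem A(i) for the density $\de/5$, and put
\[s=t=2JK^d+2,\qquad P=(t+3)p,\qquad\eta=e^{-P}.\]
Thus $\eta h^{-t}\le e^{-3p}$. Let $I_j$ be the shortest interval containing $\ell_j([M]^d)$, and replace $S_j$ by $S_j\cap I_j$. Lemma \ref{regularity} provides $\BB_j$, $E_j$ and $g_j$. We extend functions on $I_j$ by zero and set
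\[G(x)=\prod_jg_j(\ell_j(x)).\]
Note that $\prod_j\1_{I_j}(\ell_j(x))=\1_{[M]^d}(x)$.

\medskip\noindent\emph{Step 1: the cubes.}
Put $M_0=M$ and $M_j=\lfloor M_{j-1}^{\gamma/4}\rfloor$. If $C$ is large, then $M_J\ge M^{\exp(-p^C)}$ and $\log M_J\ge1/\gamma$. At stage $j$ we subdivide each cube of side $M'=M_{j-1}$, apart from a proportion $O(1/M_j)$, into cubes of side $M_j$. Each new cube will be mapped by $\ell_j$ into $E_j$ or into one atom of $\BB_j$.

After rescaling, the cube is $[M']^d$, and its image under $\ell_j$ spans an interval $I'$ with $M'\le|I'|\ll M'$. Partition $I'$ by Lemma \ref{regularity}(b). Discard the progressions of length less than $M'^{\gamma/2}$; together they contain $O(M'^{1-\gamma/2})$ integers. Each remaining progression $\Pi$ has common difference $q\ll M'^{1-\gamma/2}$. Tile $\Z^d$ by translates of $q[M_j]^d$, and keep the tiles contained in $[M']^d\cap\ell_j^{-1}(\Pi)$. Tiles kept for different $\Pi$ are disjoint.

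A point $y\in[M']^d\cap\ell_j^{-1}(\Pi)$ is lost only if it is within $qM_j\ll M'^{1-\gamma/4}$ of the boundary, or if $\ell_j(y)$ is among the first or last $O(M_j)$ terms of $\Pi$. Over all $\Pi$, there are $O(M'^{1-\gamma/4})$ such terms. Each value of $\ell_j$ is taken at most $M'^{d-1}$ times, so the proportion lost is $O(M'^{-\gamma/4})$, as claimed.

After $J$ stages, discard the cubes that some $\ell_j$ maps into $E_j$. In total $O(\eta M^d)$ points are uncovered, which is at most $e^{-2p}M^d$. Every $g_j\circ\ell_j$ is constant on each remaining cube. We suppose that \eqref{uneven} fails for these cubes, and find a constellation in $A$.

\medskip\noindent\emph{Step 2: $G$ is comparable to $h$ on much of $A$.}
Let $n=\lceil10J/h\rceil$, round each $g_j$ down to a multiple $\tilde g_j$ of $1/n$, and put $\tilde G=\prod_j\tilde g_j\circ\ell_j$. Then $0\le G-\tilde G\le h/10$. Define subsets of $[M]^d$ by
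\[\Omega^+=\{\tilde G>3h/2\},\qquad\Omega^-=\{\tilde G<h/2\}.\]
Each is a disjoint union of at most $(n+1)^J$ sets $\bigcap_j\ell_j^{-1}(B_j)$, where $B_j$ is $\BB_j$-measurable. On each of these sets, replace the functions $\1_{S_j}\1_{B_j}$ by $g_j\1_{B_j}$ one at a time. Lemmas \ref{counting} and \ref{regularity}(a) give
\[\Big|\sum_{x\in\Omega^\pm}(\1_H-G)(x)\Big|\ll\eta h^{-J}M^d\le e^{-3p}M^d.\]
On the other hand, $\tilde G$ is constant on every cube and \eqref{uneven} fails, so
\[\Big|\sum_{x\in\Omega^\pm}(\1_H(x)-h)\Big|\le(\eps h+e^{-2p})M^d\le2\eps hM^d.\]
On each of $\Omega^\pm$, the function $G-h$ has constant sign and absolute value at least $2h/5$. It follows that $|\Omega^\pm|\le8\eps M^d$, and then that $|H\cap\Omega^\pm|\le10\eps hM^d$. As $20\eps=\de/2$, we obtain
\begin{equation}\label{half}
|\{x\in A:\ h/2\le G(x)\le2h\}|\ge\de hM^d/2.
\end{equation}

\medskip\noindent\emph{Step 3: the weight.}
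Define
\[\nu_j=\1_{I_j}+\frac{\1_{S_j}-g_j}{\max(g_j,h/2)},\qquad W(x)=\prod_j\nu_j(\ell_j(x)).\]
By Lemma \ref{regularity}(a),
\begin{equation}\label{uniform}
0\le\nu_j\le3/h,\qquad\|\nu_j-\1_{I_j}\|_{U^{s+1}(I_j)}\le2\eta/h.
\end{equation}
If $G(x)\ge h/2$, then $g_j(\ell_j(x))\ge h/2$ for every $j$, so $W(x)=\1_H(x)/G(x)$. Thus \eqref{half} gives
\begin{equation}\label{mass}
\sum_{x\in A}W(x)\ge\de M^d/4.
\end{equation}

\medskip\noindent\emph{Step 4: a random grid.}
Let $R=\lfloor\de^2M/(10^5dK)\rfloor$. For $x\in\Z^d$ and $r\in[R]$, give the grid $x+r[K]^d$ the weight
\[w(x,r)=\prod_j\ \prod_{a\in\ell_j([K]^d)}\nu_j(\ell_j(x)+ar),\]
where each value $a$ is used once. For $v\in[K]^d$ we have
\[\EE_{r\in[R]}\,w(y-rv,r)=W(y)D_v(y),\]
where
\[D_v(y)=\EE_{r\in[R]}\prod_j\ \prod_{a\in\ell_j([K]^d-v)\setminus\{0\}}\nu_j(\ell_j(y)+ar).\]
Let $D_v^0$ be the same expression with $\1_{I_j}$ in place of $\nu_j$. Then $0\le D_v^0\le1$, and $D_v^0=1$ on all but $2dKRM^{d-1}$ points of $[M]^d$.

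Expand $\sum_yW(y)D_v(y)^i$ for $i=0,1,2$. The forms that occur are among
\[\ell_j(y),\quad\ell_j(y)+ar,\quad\ell_j(y)+ar'\quad(a\ne0),\qquad r,\quad r',\]
the last two carrying the function $\1_{[R]}$. There are at most $t$ of them, and they are pairwise non-proportional. Telescoping with Lemma \ref{counting} and \eqref{uniform}, we get
\[\sum_yW(y)D_v(y)^i=\sum_{y\in[M]^d}D_v^0(y)^i+O(e^{-3p}M^d)\qquad(i=0,1,2).\]
In particular, $\sum W\le1.01M^d$ and $\sum W(D_v-1)^2\le3\cdot10^{-5}\de^2M^d$. By the Cauchy--Schwarz inequality, $\sum W|D_v-1|\le\de M^d/100$. Together with \eqref{mass}, this shows that for every $v$,
\[\sum_x\EE_r\,w(x,r)\1_A(x+rv)\ge0.24\,\de M^d,\qquad\sum_x\EE_r\,w(x,r)\le1.1M^d.\]
Averaging over $v$, we find $x$ and $r$ such that $\{v\in[K]^d:x+rv\in A\}$ has density at least $\de/5$. This set contains a constellation of shape $F$, and hence so does $A$. This is a contradiction.
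\end{proof}

\section{The sampling argument.}

A \emph{system} is a finite set $X$ with a permutation $T$. Fix $n$. For $k\ge2$ and $\rr\in\N^n$, a \emph{$k$-box with steps} $\rr$ is a family
\[T^{u\cdot\rr}x,\qquad u\in\{0,\dots,k-1\}^n.\]
Fix also $k_1,\dots,k_d\ge2$, and let $S_i$ be subsets of systems $(X_i,T_i)$. A \emph{box} in $S_1\times\dots\times S_d$ is a product of $k_i$-boxes contained in $S_i$, all with the same steps. Averages over boxes are taken with multiplicity.

We shall need to restrict the steps to small sets of the following kind.

\begin{defin}
Let $L\in\N$. The $L$-tree of depth $0$ consists of the empty tuple. An $L$-tree of depth $n\ge1$ is a set
\[\RR=\bigcup_{\la\in[L]}\{\la q\}\times\RR_\la\subseteq\N^n,\]
where $q\in\N$ and each $\RR_\la$ is an $L$-tree of depth $n-1$.
\end{defin}

Such a tree has $L^n$ elements, and $[L]^n$ is an example.

\begin{defin}
A product $Z=S_1\times\dots\times S_d$ is $(L,\eps)$-good if the following holds. For every $L$-tree $\RR$ of depth $n$ and every $f:Z\to[0,1]$, there is a box in $Z$ with steps in $\RR$ on which the average of $f$ is at least $\EE_Zf-\eps$.
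\end{defin}

\begin{prop}\label{sampling}
Given $n$, the $k_i$ and $0<\eps<1$, there is $C$ such that the following hold for $p\ge2$.

(a) If $S_1$ has density at least $e^{-p}$ in $X_1$, then it is $(L,\eps)$-good for all $L\ge\exp(p^C)$.

(b) Suppose that $Z=S_1\times\dots\times S_{d-1}$ is $(L,\eps)$-good and that $S_d$ has density at least $e^{-p}$ in $X_d$. Then $Z\times S_d$ is $(L',3\eps)$-good provided that
\[\log L'\ge\begin{cases}(p+\log L)^C&\text{if }k_d=2,\\ (pL)^C&\text{if }k_d\ge3.\end{cases}\]
\end{prop}

In the next two lemmas, $B$ is a subset of a system $(X,T)$ of density $\beta\ge e^{-P}$, where $P\ge2$. Given $k$ and $L$, we put $P_*=P+\log L$ if $k=2$, and $P_*=PL$ if $k\ge3$.

\begin{lemma}\label{onestep}
For every $q\in\N$ there is $q'\in\N$ with $Lq'\le\exp(P_*^C)$ such that each of the sets
\[B_\la=\bigcap_{i=0}^{k-1}T^{-i\la q'q}B,\qquad\la\in[L],\]
has density at least $\exp(-P_*^C)$. Here $C$ depends only on $k$.
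\end{lemma}

\begin{proof}
We average in the manner of Varnavides \cite{V}. Let $M=\lceil\exp(P_*^{C_0})\rceil$ with $C_0$ large. For a proportion at least $\beta/2$ of the points $x\in X$, the set
\[B(x)=\{t\in[M]:T^{qt}x\in B\}\]
has density at least $\beta/2$.

Suppose that $k=2$. By Proposition \ref{multiples} in the Appendix, for each such $x$ there is $q'\le M/L$ with $q'[L]\subseteq B(x)-B(x)$. One value of $q'$ serves for a proportion at least $\beta/2M$ of all $x$. For these $x$ and any $\la\in[L]$, there is $t\in[M]$ with $T^{qt}x\in B_\la$. Hence $B_\la$ has density at least $\beta/2M^2$.

Suppose that $k\ge3$ and $L=1$. By Theorem B, each of the dense sets $B(x)$ contains a $k$-term progression. There are at most $M^2$ possibilities for its first term and its difference $q'$. So for some $q'\le M$ the set $B_1$ has density at least $\beta/2M^2$.

For $k\ge3$ and general $L$, apply the last case to $B^L\subseteq X^L$ and the permutation $T\times T^2\times\dots\times T^L$. The resulting set is $B_1\times\dots\times B_L$, and each factor is at least as dense as this product.
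\end{proof}

\begin{lemma}\label{subtree}
There is $C=C(k,n)$ with the following property. If $L'\ge\exp(P_*^C)$, then every $L'$-tree of depth $n$ contains an $L$-tree $\RR'$ such that, for every $\rr\in\RR'$, the set $B$ contains a $k$-box with steps $\rr$.
\end{lemma}

\begin{proof}
For $n=0$ this says that $B$ is nonempty. For $n\ge1$, write the tree as $\bigcup_{\mu\in[L']}\{\mu q\}\times\RR_\mu$, and take $q'$ and $B_\la$ from Lemma \ref{onestep}. Passing from $B$ to $B_\la$ replaces $P_*$ by at most a fixed power of it. So, if $C$ is large enough, the induction hypothesis applies to $B_\la$ and $\RR_{\la q'}$, and gives an $L$-tree $\RR'_\la$. Take $\RR'=\bigcup_{\la\in[L]}\{\la q'q\}\times\RR'_\la$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sampling}]
(a) The set $B=\{x\in S_1:f(x)\ge\EE f-\eps\}$ has at least $\eps|S_1|$ elements. Lemma \ref{subtree}, applied to find a $1$-tree, gives a box inside $B$.

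(b) Let $f:Z\times S_d\to[0,1]$ and an $L'$-tree $\RR$ be given. Put $\bar f(z)=\EE_{y\in S_d}f(z,y)$. Let $m$ be the least positive integer with
\[2e^{-2m\eps^2}(k_dL)^n\le\eps,\]
so that $m\ll1+\log L$. For a sample $\yy=(y_1,\dots,y_m)\in S_d^m$, define
\[E(\yy)=\{z\in Z:\ \EE_{b\in[m]}f(z,y_b)<\bar f(z)-\eps\}.\]
By Hoeffding's inequality, a given $z$ belongs to $E(\yy)$ for a proportion at most $e^{-2m\eps^2}$ of the samples. By Markov's inequality, the set
\[B=\{\yy\in S_d^m:\ |E(\yy)|\le2e^{-2m\eps^2}|Z|\}\]
contains at least half of $S_d^m$. Its density in $X_d^m$ is therefore at least $e^{-mp-1}$.

Let $T_d$ act diagonally on $X_d^m$, and apply Lemma \ref{subtree} with $k=k_d$ and $P=mp+1$. The hypothesis on $L'$ permits this. We obtain an $L$-tree $\RR'\subseteq\RR$ and samples $\yy^\rr$, for $\rr\in\RR'$, such that
\[T_d^{u\cdot\rr}\yy^\rr\in B\qquad\text{for all }u\in\{0,\dots,k_d-1\}^n.\]
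Let $E$ be the union of the $(k_dL)^n$ sets $E(T_d^{u\cdot\rr}\yy^\rr)$. By the choice of $m$ we have $|E|\le\eps|Z|$. The function $f'=\bar f\,\1_{Z\setminus E}$ thus has mean at least $\EE f-\eps$. Moreover, for all $z\in Z$, $\rr\in\RR'$ and $u$,
\begin{equation}\label{sample}
\EE_{b\in[m]}f(z,T_d^{u\cdot\rr}y_b^\rr)\ge f'(z)-\eps.
\end{equation}

Since $Z$ is $(L,\eps)$-good, it contains a box with steps $\rr\in\RR'$ on which $f'$ has average at least $\EE f-2\eps$. Average \eqref{sample} over $z$ in this box and over $u$, and choose the best $b$. The product of this box with $(T_d^{u\cdot\rr}y_b^\rr)_u$ is a box in $Z\times S_d$ on which $f$ has average at least $\EE f-3\eps$.
\end{proof}

\noindent\textbf{Remark:} The restriction on $F$ in Theorem \ref{product}(i) comes only from the factor $L$ in $P_*$ when $k\ge3$. It would disappear if, under the hypotheses of Proposition \ref{multiples} with $C$ depending on $k$, one could find $k$-term progressions with each of the differences $q,2q,\dots,Lq$. We have not proved this for any $k\ge3$.

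\section{Proof of the main results.}

\subsection{Proof of Theorem \ref{main}.}
Suppose that $A$ contains no constellation of shape $F$. Put
\[p=(\log\log N)^c,\qquad\theta=1/p,\qquad\de_0=\de/e,\qquad\eps=\de_0/40.\]
For a cube $Q\subseteq[N]^d$ let $a_Q=|A\cap Q|/|Q|$, and define
\[\Phi(Q)=a_Q/h_Q^{1-\theta},\]
with $\Phi(Q)=0$ if $h_Q=0$. Then $\Phi(Q)\le h_Q^\theta\le1$ and $\Phi([N]^d)\ge\de_0$.

Let $Q$ be a cube of side $M$ with $\Phi(Q)\ge\de_0$. Then $a_Q\ge\de_0h_Q$ and $h_Q\ge e^{-p'}$, where $p'=p\log(1/\de_0)\ge p$. The affine identification of $Q$ with $[M]^d$ turns $H\cap Q$ into an $\LL$-set, and $A\cap Q$ into a set without constellations of shape $F$. Provided that $\log\log M\ge p'^C$, Proposition \ref{dichotomy} applies with parameters $\de_0$ and $p'$, and gives a family of subcubes $Q'$.

Let $\xi$ be the conditional expectation of $\1_H/h_Q$ with respect to the partition of $Q$ into these subcubes and the uncovered set. Then $\EE_Q\xi=1$, and \eqref{uneven} gives
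\[\EE_Q(1-\xi)_+=\tfrac12\EE_Q|\xi-1|\ge\eps/2.\]
The function $1+(1-\theta)(x-1)-x^{1-\theta}$ is convex on $[0,\infty)$ and vanishes with its derivative at $1$. Its second derivative is at least $\theta/2$ on $(0,1]$, so the function is at least $\theta(1-x)_+^2/4$. Hence
\[\EE_Q\,\xi^{1-\theta}\le1-\theta\eps^2/16.\]
Write $\Phi^*=\max_{Q'}\Phi(Q')$. Summing the inequalities $a_{Q'}\le\Phi^*h_{Q'}^{1-\theta}$, we obtain
\[a_Q\le\Phi^*h_Q^{1-\theta}(1-\theta\eps^2/16)+e^{-2p'}.\]
Thus $\Phi(Q)\le\Phi^*(1-\theta\eps^2/16)+e^{-p}$. For large $N$ we have $e^{-p}\le\de_0\theta\eps^2/32$, and therefore
\[\Phi^*\ge(1+\theta\eps^2/32)\,\Phi(Q).\]

Pass to a subcube attaining $\Phi^*$, and repeat. As $\Phi\le1$, this is possible at most $O(p)$ times. Each step lowers $\log\log M$ by at most $p'^C$. Initially $\log\log N=p^{1/c}$, so for $c=1/(C+2)$ and large $N$ the condition $\log\log M\ge p'^C$ still holds when the process must stop. This contradiction proves the theorem.\qed

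\subsection{Proof of Theorem \ref{product}.}
After a translation, we may assume that
\[F\subseteq\{(a_1\sigma_1,\dots,a_d\sigma_d):\sigma\in\Sigma\},\qquad\Sigma=\prod_{i=1}^d\{0,\dots,k_i-1\},\]
where $a_i\in\N$. In case (i) we can take $k_2=\dots=k_d=2$, and in case (ii) we take $k_1,k_2\ge3$. Choose $n$ by Theorem A(ii) for the alphabet $\Sigma$ and the density $\de/2$. Regard $S_i$ as a subset of $X_i=\Z/2N\Z$, with $T_ix=x+a_i$. Its density is at least $e^{-p}$, where $p=(\log N)^c+1$.

Apply Proposition \ref{sampling}(a) with $\eps=\de/(2\cdot3^{d-1})$, and then apply part (b) $d-1$ times. This shows that $S_1\times\dots\times S_d$ is $(L,\de/2)$-good for an $L$ that we now estimate. In case (i), $\log L\le p^C$. In case (ii), part (a) holds with
\[L_1=\lceil\exp(((\log\log N)^c+1)^C)\rceil,\]
which is $(\log N)^{o(1)}$ for small $c$, and then $\log L\le(pL_1)^C$. In both cases $L\le\sqrt N$ if $c$ is small and $N$ is large.

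Take $f=\1_A$ and the tree $[L]^n$. The points of a box are indexed by $\Sigma^n$. We obtain a box, with steps $(r_1,\dots,r_n)\in[L]^n$, in which a proportion at least $\de/2$ of the words index points of $A$. These words contain a combinatorial line. Let $r$ be the sum of the $r_j$ over its variable positions, and let $x\in A$ be the point corresponding to the letter $0$. Then
\[x+r(a_1\sigma_1,\dots,a_d\sigma_d)\in A\pmod{2N}\qquad\text{for all }\sigma\in\Sigma.\]
Since $x\in[N]^d$ and $1\le r\le n\sqrt N$, all coordinates on the left lie in $[2N]$. The inclusions therefore hold in $\Z^d$, and $x+rF\subseteq A$.\qed

\begin{proof}[Proof of Corollary \ref{reciprocal}]
By partial summation, $|S\cap[N]|\ge N/(\log N)^2$ for infinitely many $N$. Theorem \ref{product}(i) applies to $A\cap[N]^d$ for all large such $N$. Deleting finitely many points of $A$ does not affect the hypothesis, so there are infinitely many constellations.
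\end{proof}

\section{Appendix: Multiples in a difference set.}

\begin{prop}\label{multiples}
There is an absolute constant $C$ such that the following holds for $P\ge2$, $L\le e^P$ and $M\ge\exp(P^C)$. If $B\subseteq[M]$ has density at least $e^{-P}$, then $\{q,2q,\dots,Lq\}\subseteq B-B$ for some $q\in\N$.
\end{prop}

The proof is the argument of Kelley and Meka \cite{KM}, in the Bohr set form of Bloom and Sisask \cite{BS}, applied to whichever multiplier fails most often.

Let $G$ be a cyclic group of prime order. For a set $\Gamma$ of $m\ge1$ characters and $0<\rho\le2$, the Bohr set of rank $m$ and radius $\rho$ is
\[U=\{x\in G:|\chi(x)-1|\le\rho\text{ for all }\chi\in\Gamma\}.\]
We write $U_\tau$ for the Bohr set with the same characters and radius $\tau\rho$. The following facts are standard; see \cite{SS}. One has $|U|\ge(\rho/C)^m|G|$. For some $\tau\in[1/2,1]$ the set $U_\tau$ is \emph{regular}. A regular $U$ satisfies $|U_{1+\tau}|=(1+O(m|\tau|))|U|$ when $m|\tau|$ is sufficiently small. Multiplication by a nonzero residue preserves rank, radius and regularity.

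\begin{thmD}[Schoen--Sisask {\cite[Theorem 5.4]{SS}}]
Let $\Delta\ge2$, and let $W$ be a regular Bohr set of rank $m$ and radius $\rho$. Suppose that $A_2\subseteq W$ satisfies $|A_2|\ge e^{-\Delta}|W|$, and that $A_1,D\subseteq G$ satisfy $0<|A_1|\le|D|\le e^\Delta|A_1|$. Then there is a regular Bohr set $U'$, of rank at most $m+\Delta^C$ and radius at least $\rho m^{-C}\exp(-\Delta^C)$, such that for all $z\in U'$,
\[\Big|\EE_{a_1\in A_1,\,a_2\in A_2}\big(\1_D(a_1-a_2+z)-\1_D(a_1-a_2)\big)\Big|\le1/100.\]
\end{thmD}

This is the cited theorem applied to a regular $W_\tau$ with $\tau\asymp1/m$, for which $|A_2+W_\tau|\le2e^\Delta|A_2|$.

\begin{proof}[Proof of Proposition \ref{multiples}]
Embed $B$ in a cyclic group $G$ of prime order between $4M$ and $8M$. It suffices to find a nonzero $q\in G$ with $\la q\in B-B$ for all $\la\in[L]$. Indeed, let $b_\la\in(-M,M)$ be the corresponding integer differences. Then $b_{\la+1}-b_\la-b_1$ is a multiple of $|G|$ of absolute value less than $3M$, so $b_\la=\la b_1$.

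Suppose that there is no such $q$. Let $U$ be a regular Bohr set of rank $m$, and let $A$ be the intersection of $U$ with a translate of $B$, of relative density $\al\ge e^{-P}/8$. We begin with $U=G$, and show that $\al$ can always be increased by a factor $3/2$.

\medskip\noindent\emph{A large moment.}
Put $f=\al^{-1}\1_A-\1_U$ and
\[\phi(x)=\frac{|A\cap(A+x)|}{\al^2|U|},\qquad\psi(x)=\frac1{|U|}\sum_yf(y)f(y-x).\]
By regularity, $\psi=\phi-1+O(m\tau/\al)$ on $U_\tau$. Fix $\tau\asymp\al/m$ for which this error is at most $1/100$. Choose regular Bohr sets $V=U_{\tau_1}$ and $V'=V_{\tau_2}\subseteq V$, with $\tau/8L\le\tau_1\le\tau/4L$ and $\tau_2\asymp1/m$, such that $|V-V'|\le2|V|$. We check at the end that $|V|\ge2$.

Let $q=v_1-v_2+v_1'-v_2'$, where $v_i\in V$ and $v_i'\in V'$ are independent and uniform. Then $\la q\in U_\tau$ for all $\la\in[L]$, and $q\ne0$ with probability at least $1/2$. By our assumption, there is $\la\in[L]$ such that $\phi(\la q)=0$ with probability at least $1/2L$. On that event $\psi(\la q)\le-0.99$.

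The function $\psi$, its powers, and the law of $\la q$ all have nonnegative Fourier coefficients. Hence every moment of $\psi(\la q)$ is nonnegative. For even $r$, the binomial theorem now gives
\[\EE(1+\psi(\la q))^r\ge\EE(1-\psi(\la q))^r\ge1.99^r/2L.\]
Choose an even $r\ll P$ with $1.99(2L)^{-1/r}\ge1.91$ and $100\cdot1.8^r+2<1.9^r$. By Minkowski's inequality, $\EE\,\phi(\la q)^r\ge1.9^r$. Fixing suitable values of $v_2$ and $v_1'$, we obtain a translate $W_1$ of $\la V$ such that, with $W_2=\la V'$,
\begin{equation}\label{moment}
\EE_{w_1\in W_1,\,w_2\in W_2}\,\phi(w_1-w_2)^r\ge1.9^r.
\end{equation}

\medskip\noindent\emph{Sifting.}
Let $D=\{x\in W_1-W_2:\phi(x)\ge1.8\}$. For $s\in G^r$ and $i=1,2$, put
\[A_i(s)=W_i\cap(A+s_1)\cap\dots\cap(A+s_r),\qquad\al_i(s)=|A_i(s)|/|W_i|.\]
Let $b(s)$ be the proportion of pairs in $A_1(s)\times A_2(s)$ whose difference is not in $D$, taken to be $0$ if there are no pairs. A given pair $(w_1,w_2)$ lies in this product for exactly $(\al^2|U|\phi(w_1-w_2))^r$ values of $s$. Writing $\Lambda=(\al^2|U|)^r$ and using \eqref{moment}, we have
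\[\sum_s\al_1(s)\al_2(s)\ge1.9^r\Lambda,\qquad\sum_s\al_1(s)\al_2(s)b(s)\le1.8^r\Lambda.\]
Also $\sum_s\al_i(s)=|A|^r$, so the terms with $\min_i\al_i(s)<\al^r$ contribute at most $2\Lambda$ to the first sum. Those with $b(s)>1/100$ contribute at most $100\cdot1.8^r\Lambda$. By the choice of $r$, some $s$ is of neither kind. For this $s$, the sets $A_i=A_i(s)$ satisfy
\[|A_i|\ge\al^r|W_i|,\qquad\EE_{a_1\in A_1,\,a_2\in A_2}\1_D(a_1-a_2)\ge0.99.\]

\medskip\noindent\emph{The increment.}
We have $0<|D|\le2\al^{-r}|A_1|$. If $|A_1|>|D|$, keep only the $|D|$ elements $a_1$ for which $\EE_{a_2}\1_D(a_1-a_2)$ is largest; this does not decrease the last average. Apply Theorem D with $W=W_2$ and $\Delta\ll P^2$. It gives a regular Bohr set $U'$ with
\[\EE_{a_1,a_2}\,\EE_{z\in U'}\,\phi(a_1-a_2+z)\ge0.98\cdot1.8>3/2.\]
So there is $x$ with $\EE_{z\in U'}|A\cap(A+x+z)|\ge\frac32\al|A|$. Consequently, for some $a\in A$, a proportion at least $\frac32\al$ of the $z\in U'$ satisfy $a-x-z\in A$. As $U'$ is symmetric, a translate of $B$ has relative density at least $\frac32\al$ in $U'$.

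Each step increases the rank by $P^{O(1)}$ and multiplies the radius by at least $m^{-O(1)}\exp(-P^{O(1)})$. During the first $O(P)$ steps, all the Bohr sets used therefore have size at least $\exp(-P^{O(1)})|G|$. This is at least $2$ if $C$ is large. But after $O(P)$ steps the density exceeds $1$, a contradiction.
\end{proof}

\end{document}
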